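\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{{\bf Theorem}}
\newtheorem{corollary}[subsection]{{\bf Corollary}}
\newtheorem{proposition}[subsection]{{\bf Proposition}}
\newtheorem{lemma}[subsection]{{\bf Lemma}}
\numberwithin{equation}{section}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QZ}{\mathbb{Q}/\mathbb{Z}}

\begin{document}
\baselineskip=14pt
\title[Noether's problem without cohomological obstructions]
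{A counterexample to Noether's problem with no cohomological obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Let $G$ be a finite group and $V$ a faithful complex representation of $G$. The Bogomolov multiplier and the higher unramified cohomology groups obstruct the rationality of $\C(V)^G$. We prove that these obstructions, taken all together, do not decide Noether's problem. There is an explicit solvable group of order $2^43^{38}$ for which a smooth projective model of $V/G$ is universally $\CH_0$-trivial, so that all of its unramified cohomology is trivial over every extension of $\C$, while $\C(V)^G$ is not retract rational. The first assertion is proved by means of cubic curves on Severi--Brauer surfaces. The second comes from a nonlinear $3$-adic invariant of $G$-torsors, the tensor square of a differential form in characteristic $3$.
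\end{abstract}
\maketitle

\section{Introduction}
\label{s:intro}

\noindent
Let $G$ be a finite group acting faithfully on a complex vector space $V$. {\it Noether's problem} asks whether the field of invariants $\C(V)^G$ is purely transcendental over $\C$. Following Saltman \cite{Sal84b}, call this field {\it retract rational} if the identity map of a dense open subset of $V/G$ factors through an open subset of an affine space. Rational and stably rational fields have this property. It implies in turn that a smooth projective model $X$ of $V/G$ is {\it universally $\CH_0$-trivial}, meaning that the degree map $\CH_0(X_K)\to\Z$ is an isomorphism for every field $K\supseteq\C$. By a theorem of Merkurjev \cite{Mer08}, this condition says precisely that $X$ has no nonconstant unramified elements in any cycle module. In particular, it forces the unramified cohomology groups $\HH^n_{\rm nr}(\C(V)^G,\QZ)$ of Colliot-Th\'el\`ene and Ojanguren \cite{CO89} to vanish for all $n>0$.

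The negative answers to Noether's problem over $\C$ have come from these groups. Saltman \cite{Sal84} gave the first examples using $\HH^2_{\rm nr}$, and Bogomolov \cite{Bog88} described that invariant in terms of $G$ alone. It is now called the {\it Bogomolov multiplier} $\B_0(G)$. Much work has gone into criteria for its vanishing. For instance, Jezernik and Moravec \cite{JM13} showed that $\B_0(G)=0$ once the commuting probability of $G$ exceeds $1/4$. Peyre \cite{Pey08} found that $\B_0(G)=0$ does not guarantee rationality, since $\HH^3_{\rm nr}$ may still be nonzero, and Hoshi, Kang and Yamasaki \cite{HKY20} exhibited this among groups of order $243$. Positive answers, such as the recent one for alternating groups \cite{STZ26}, rest on direct constructions. To our knowledge, in every published example of a finite group for which $\C(V)^G$ is not stably rational, some unramified cohomology group of positive degree is nonzero.

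This raises the question of whether the vanishing of all the cohomological obstructions is sufficient. We show that it is not, even for retract rationality.

\begin{theorem}
\label{t:main}
There is a solvable group $G$ of order $2^43^{38}$ with the following properties. Let $V$ be a faithful complex representation of $G$ and $X$ a smooth projective model of $V/G$. Then
\begin{enumerate}
\item[(i)] $X$ is universally $\CH_0$-trivial;
\item[(ii)] $\C(V)^G$ is not retract rational;
\item[(iii)] every dominant rational map $\PP^{\dim V}\dashrightarrow X$ has degree divisible by $3$.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{c:main}
For this group $G$, Noether's problem over $\C$ has a negative answer, although $\B_0(G)=0$ and $\HH^n_{\rm nr}(\C(V)^G,\QZ)=0$ for all $n>0$. More generally, the map $\HH^n(K,\QZ)\to\HH^n_{\rm nr}(K(V)^G/K,\QZ)$ is an isomorphism for all $n$ and all fields $K\supseteq\C$.
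\end{corollary}

The group has the form $G=(P_0\times P_0)\rtimes C$, where $P_0$ is a $3$-group and $|C|=16$. A $P_0$-torsor gives two Brauer classes that are split by three given cubic extensions. In Section \ref{s:cycles} we show that the zero-cycle attached to a torsor is an affine function of each Brauer class. Averaging over $C$ then proves (i). Cubic curves on Severi--Brauer surfaces are classical, see \cite{dJH12}; the point here is that such a curve can be passed through nine prescribed points. The use of automorphisms to kill zero-cycles goes back to work on Bloch's conjecture, such as \cite{IM79}, and a related linearity statement for three-dimensional tori is due to Merkurjev \cite{Mer08b}.

In Section \ref{s:forms} we attach to a $P_0$-torsor over a $3$-adically valued field a differential $3$-form over the residue field, and we bound its poles. The two copies of $P_0$ give a $6$-form, on which $C$ acts by a nontrivial character of order $2$. Its tensor square is an invariant of $G$-torsors. In Section \ref{s:retract} we show that this invariant is constant in rational families, which yields (ii) and (iii). Obstructing rationality by tensor powers of forms in positive characteristic is Koll\'ar's idea \cite{Kol95}. Totaro \cite{Tot16} observed that the forms themselves obstruct universal $\CH_0$-triviality, and our example exploits the gap between the two. The passage from symbols to forms is modelled on Bloch and Kato \cite{BK86}, and the treatment of tame ramification on the Reid--Tai criterion \cite{Rei80,Tai82}. We prove what we need from these sources directly.

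\section{Torsors and zero-cycles}
\label{s:cycles}

\noindent
All fields of characteristic zero in Sections \ref{s:cycles}--\ref{s:retract} contain $\C$. Fix a primitive cube root of unity $\zeta$ and use it to identify $\F_3$ with $\mu_3$. The class of the symbol algebra of degree $3$ is denoted by $(a,b)\in\Br(K)$. Recall that $(a,b)=0$ if and only if $b$ is a norm from $K(a^{1/3})$, and that every class split by $K(a^{1/3})$ has the form $(a,b)$, see \cite[Section 4.7]{GS06}.

Let $H$ be the nonabelian group of order $27$ and exponent $3$. Choose a basis $\chi_1,\chi_2$ of $\operatorname{Hom}(H,\F_3)$ and put $\chi_3=\chi_1+\chi_2$. Let $\Sigma$ be the disjoint union of the three $H$-sets $H/\ker\chi_i$. Define
\[
A=\F_3^{\Sigma}/\F_3,\qquad P_0=(A\otimes\F_3^2)\rtimes H,\qquad P=P_0\times P_0,
\]
where $\F_3\subset\F_3^\Sigma$ consists of the constant functions and $H$ acts trivially on $\F_3^2$. Then $|A|=3^8$ and $|P_0|=3^{19}$. The group $\GL_2(\F_3)$ acts on $P_0$ through $\F_3^2$ and centralizes $H$. Put
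\[
r_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
r_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
and let
\[
C=\langle(-1,1),\,(1,-1),\,(r_1,r_1),\,(r_2,r_1r_2)\rangle\le\GL_2(\F_3)^2,
\qquad G=P\rtimes C.
\]
The cosets of $\{\pm1\}^2$ in $C$ are represented by $(1,1)$, $(r_1,r_1)$, $(r_2,r_1r_2)$ and $(r_1r_2,r_2)$. Hence $|C|=16$ and $|G|=2^43^{38}$. Note also that
\begin{equation}
\label{e:C}
\text{if exactly one component of $(g_1,g_2)\in C$ is nontrivial, then it equals $-1$.}
\end{equation}

An $H$-torsor $h$ over $K$ determines, via $\chi_1$ and $\chi_2$, classes $y_1,y_2\in K^\times/K^{\times3}$ with $(y_1,y_2)=0$, and all such pairs occur. Put
\[
y_3=y_1y_2,\qquad y_4=y_1/y_2,\qquad L_i=K[T]/(T^3-y_i),\qquad E=L_1\times L_2\times L_3.
\]
The twist ${}_hA$ is the cokernel of $\mu_3\to R_{E/K}\mu_3$, so there is an exact sequence
\begin{equation}
\label{e:exact}
E^\times\longrightarrow\HH^1(K,{}_hA)\overset{\partial}{\longrightarrow}\Br(E/K)\longrightarrow0,
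\end{equation}
where $\Br(E/K)=\ker(\Br K\to\Br E)$ is killed by $3$. Every $P_0$-torsor above $h$ comes from a pair of elements of $\HH^1(K,{}_hA)$, and so gives a pair $Q_1,Q_2\in\Br(E/K)$. This pair is the obstruction to lifting the torsor to the central extension $(\F_3^\Sigma\otimes\F_3^2)\rtimes H$ of $P_0$. It therefore depends only on the torsor, and it transforms linearly under $\GL_2(\F_3)$.

Let $\Gamma$ be any finite group with a faithful representation $V$, and let $W$ be a dense open subset of the quotient of the free locus of $V$. The twist of $V$ by a $\Gamma$-torsor $\xi$ over $K$ is a $K$-vector space. Its $K$-points lying over $W$ are dense, and their images are exactly the points of $W(K)$ at which the fibre of $V\to V/\Gamma$ is $\xi$. We say that two $\Gamma$-torsors over $K$ are {\it linked} if they are the fibres at $0$ and $\infty$ of a $\Gamma$-torsor over an open subset of $\PP^1_K$ containing these points.

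\begin{lemma}
\label{l:linked}
Every $\Gamma$-torsor over $K$ is linked to the trivial one in each of the following cases:
\begin{enumerate}
\item[(a)] $\C(V)^\Gamma$ is retract rational;
\item[(b)] there is a dominant rational map $\PP^{\dim V}\dashrightarrow V/\Gamma$ of degree prime to $3$, and all finite extensions of $K$ have $3$-power degree.
\end{enumerate}
\end{lemma}
\begin{proof}
After shrinking $W$, there is a morphism $W'\to W$ that is surjective on $K$-points, with $W'$ open in an affine space. In case (a) it has a section, and in case (b) it is finite \'etale of degree prime to $3$. Both torsors are thus fibres at points of $W'(K)$. Join these points by a line.
\end{proof}

Now take $\Gamma=G$, and choose $W$ so that it is also open in $X$. For a $G$-torsor $\xi$ over $K$, let $[\xi]\in\CH_0(X_K)$ be the class of a point of $W(K)$ with fibre $\xi$. Any two such points are joined by the image of a line in the twist of $V$, so $[\xi]$ is well defined. Put $e(\xi)=[\xi]-[\xi_0]$, where $\xi_0$ is the trivial torsor.

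\begin{lemma}
\label{l:curves}
Let $\sum n_iq_i$ be a principal divisor, supported on rational points, on a smooth projective curve over $K$. If $\Xi$ is a $G$-torsor over the semilocal ring at the points $q_i$, then $\sum n_ie(\Xi_{q_i})=0$. In particular, linked torsors have the same value of $e$.
\end{lemma}
\begin{proof}
The twist of $V$ by $\Xi$ is a free module over the semilocal ring. Choose an element whose value at each $q_i$ lies over $W$. It defines a morphism from the curve to $X_K$ that sends $q_i$ to a point of class $[\Xi_{q_i}]$. Push the divisor forward.
\end{proof}

The next lemma supplies the curves to which this will be applied.

\begin{lemma}
\label{l:cubic}
Let $h$ be an $H$-torsor over $K$ and $0\ne Q\in\Br(E/K)$. There exist an elliptic curve $J$ over $K$ with origin $o$, a point $q\in J(K)$, and a class $a\in\HH^1(R,{}_hA)$ over the semilocal ring $R$ of $J$ at $o,q,-q$, such that
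\[
\partial a(o)=0,\qquad\partial a(q)=Q,\qquad\partial a(-q)=-Q.
\]
\end{lemma}
\begin{proof}
The algebras $L_1,L_2,L_3$ split $Q$, so they are fields, and $Q$ is the class of a Severi--Brauer surface $Y$. The variety $R_{E/K}(Y_E)\cong R_{E/K}(\PP^2_E)$ is a $K$-rational form of $(\PP^2)^9$. Nine general points of $\PP^2$ lie on a unique cubic, and that cubic is smooth. We can therefore choose an $E$-point of $Y$ whose nine geometric points lie on a unique cubic $Z$, with $Z$ smooth. By uniqueness, $Z\subset Y$ is defined over $K$. It has a point over each $L_i$.

Let $J=\Pic^0_{Z/K}$. For every $K$-scheme $S$, the Leray spectral sequence gives an exact sequence, functorial in $S$,
\[
\Pic(Z_S)\longrightarrow\Pic_{Z/K}(S)\overset{\delta}{\longrightarrow}\HH^2(S,\mathbb G_m)\longrightarrow\HH^2(Z_S,\mathbb G_m).
\]
Thus $\delta=0$ whenever $Z$ has an $S$-point. The class $\OO(1)$ on the geometric surface $Y$ is Galois invariant and has obstruction $\pm Q$. Restrict it to $Z$ and subtract a closed point of degree $3$. Up to sign, we obtain $q\in J(K)$ with $\delta(q)=Q$.

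Apply $\delta$ to the tautological point of $J(R)$. The resulting class in $\HH^2(R,\mathbb G_m)$ takes the values $0,Q,-Q$ at $o,q,-q$. It dies over $R\otimes E$, hence it is killed by $3$. Since $R$ and $R\otimes E$ have trivial Picard groups, it comes from an element of the kernel of $\HH^2(R,\mu_3)\to\HH^2(R\otimes E,\mu_3)$. This kernel is the image of $\HH^1(R,{}_hA)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}\,{\rm(i)}]
It suffices to show that $e(\xi)=0$ for all $G$-torsors over all fields. For the generic torsor, this says that the generic point of $X$ is rationally equivalent to a $\C$-point over $\C(X)$, which gives (i) by \cite[Theorem 2.11]{Mer08}.

Chu and Kang \cite{CK01} proved that Noether's problem over $\C$ has a positive answer for the regular representation of each $p$-group of order at most $p^4$. By Lemmas \ref{l:linked} and \ref{l:curves}, $e$ therefore vanishes on torsors induced from $C$ or from $H\times H$. Any $G$-torsor $\xi$ is induced from $C$ over each factor of the \'etale algebra $\xi/C$ of degree $3^{38}$. Taking norms gives $3^{38}e(\xi)=0$. So $e$ takes values in a group on which $2$ is invertible. The same norm argument for $P$, which has index $16$, reduces the claim to torsors induced from $P$.

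Fix an $H\times H$-torsor $(h_1,h_2)$ over $K$, with algebras $E_1,E_2$. The $P$-torsors above it come from $\HH^1(K,{}_{h_1}A)^2\times\HH^1(K,{}_{h_2}A)^2$. Two elements of this group with the same Brauer classes give linked torsors. Indeed, by \eqref{e:exact} they differ by the image of a point of $(E_1^\times)^2\times(E_2^\times)^2$, and this point can be joined to $1$ by a line. Hence $e$ induces a function $\phi$ on
\[
M=\bigl(\Br(E_1/K)\otimes\F_3^2\bigr)\oplus\bigl(\Br(E_2/K)\otimes\F_3^2\bigr).
\]
We have $\phi(0)=0$. Moreover, $\phi$ is $C$-invariant, since conjugation by an element of $G$ does not change the induced $G$-torsor.

Let $x\in M$, $Q\in\Br(E_j/K)$ and $v\in\F_3^2$. For $Q\neq0$, add the class $a\otimes v$ given by Lemma \ref{l:cubic} to a constant class lifting $x$. The divisor $(q)+(-q)-2(o)$ is principal, so Lemma \ref{l:curves} yields
\begin{equation}
\label{e:jensen}
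\phi(x+Q\otimes v)+\phi(x-Q\otimes v)=2\phi(x).
\end{equation}
Write $x=(Q_1,Q_2,Q_3,Q_4)$. As $2$ is invertible on the source and the target, \eqref{e:jensen} says that $\phi$ is affine in each $Q_l$. Thus $\phi=\sum_T\phi_T$ uniquely, where $T$ runs over the nonempty subsets of $\{1,2,3,4\}$, and $\phi_T$ depends only on the $Q_l$ with $l\in T$ and is additive in each of them.

Invariance under $(-1,1)$ and $(1,-1)$ leaves only $T=\{1,2\}$, $\{3,4\}$ and $\{1,2,3,4\}$. Invariance under $(r_1,r_1)$ removes the first two. So $\phi$ is additive in all four variables. Now \eqref{e:jensen} with $v=(1,1)$ shows that $\phi$ is alternating in $Q_1,Q_2$ and also in $Q_3,Q_4$. Finally, invariance under $(r_2,r_1r_2)$ gives
\[
\phi(Q_1,Q_2,Q_3,Q_4)=\phi(Q_2,Q_1,Q_4,-Q_3)=-\phi(Q_1,Q_2,Q_3,Q_4).
\]
Hence $\phi=0$.
\end{proof}

\section{Differential forms}
\label{s:forms}

\noindent
We begin with some preparation in characteristic $3$. Let $\kappa$ be a field with $[\kappa:\kappa^3]=3^N$. Call a discrete valuation $\nu$ of $\kappa$ {\it divisorial} if its residue field has degree $3^{N-1}$ over its subfield of cubes. Extensions of $\nu$ to finite extensions of $\kappa$ are again divisorial. Write $|\cdot|_\nu$ for the absolute value, $\OO_\nu$ for the valuation ring and $\varpi$ for a uniformizer. A form, or a tensor of forms, is {\it regular} at $\nu$ if it comes from the differentials of $\OO_\nu$.

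The associated graded field of $\kappa$ has degree $3^N$ over its cubes. We say that $z_1,\dots,z_N\in\kappa$ is an {\it adapted basis} if the leading terms of the $z_i$ form a $3$-basis of the graded field. The monomials $z^I$ with $0\le I_i\le2$ then form an orthogonal basis of $\kappa$ over $\kappa^3$. One adapted basis consists of $\varpi$ and lifts of a $3$-basis of the residue field. Declaring the $\dlog z_i$ orthonormal defines a norm $\|\cdot\|_\nu$ on $\Omega^1_\kappa$ and on its exterior and tensor powers. For $f=\sum f_I^3z^I$ we have
\[
\|df\|_\nu=\max_{I\ne0}|f_I^3z^I|_\nu=|f-f_0^3|_\nu\le|f|_\nu.
\]
So the unit ball of $\Omega^1_\kappa$ is spanned over $\OO_\nu$ by all the $\dlog f$, and the norm does not depend on the adapted basis. We shall use the following consequences.
\begin{enumerate}
\item[(N1)] Every $f\notin\kappa^3$ differs by a cube from an element $f'$ of an adapted basis, and $|f'|_\nu=\|df\|_\nu$. Indeed, the leading term of $f-f_0^3$ is not a cube.
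\item[(N2)] An $n$-form of norm less than $1$ is regular. An element of $(\Omega^n_\kappa)^{\otimes2}$ of norm at most $|\varpi|_\nu^2$ is regular.
\item[(N3)] The norm is unchanged in a Galois extension of degree prime to $3$, since adapted bases remain adapted. If $g$ lies in the inertia group and $\|\omega\|_\nu\le1$, then $\|g^*\omega-\omega\|_\nu<1$. This is because $g^*f/f$ is a root of unity times a principal unit.
\end{enumerate}

For $w,u\in\kappa$, let $\mathcal W(w,u)$ be the central simple $\kappa$-algebra of degree $3$ with generators $S,T$ and relations $S^3=w$, $T^3=u$, $TS-ST=1$. Recall Jacobson's formula for a derivation $D$ and a multiplication operator $f$ in characteristic $3$:
\begin{equation}
\label{e:jacobson}
(D+f)^3=D^3+f^3+D^2(f).
\end{equation}

\begin{lemma}
\label{l:weyl}
If $\mathcal W(w,u)$ is split, then $\|dw\wedge du\|_\nu^3\le\max(1,\|dw\|_\nu\|du\|_\nu)$.
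\end{lemma}
\begin{proof}
We may assume that $w$ and $u$ are not cubes. Adding cubes to them does not change the algebra. By (N1), we may thus assume that $|w|_\nu=\|dw\|_\nu$, that $|u|_\nu=\|du\|_\nu$, and that $1,u,u^2$ are orthogonal over $\kappa^3$. The simple module can be identified with the field $\kappa(T)$, and $S$ acts on it as $f-d/dT$ for some $f=f_0+f_1T+f_2T^2$. By \eqref{e:jacobson},
\[
w=f_0^3+f_1^3u+f_2^3u^2-f_2.
\]
Put $x=f_2u$. Then $wu+x=x^3+f_0^3u+f_1^3u^2$, so orthogonality gives $|x|_\nu^3\le|wu+x|_\nu$. Hence $|x|_\nu^3\le\max(1,|wu|_\nu)$. On the other hand, $dw\wedge du=-df_2\wedge du$ has norm at most $|x|_\nu$.
\end{proof}

We now pass to mixed characteristic. Choose an absolute value on $\C$ that extends the $3$-adic one and takes all positive real values. This is possible because its values on a transcendence basis can be prescribed. Put $\lambda=\zeta-1$, so that $|\lambda|^2=|3|$. Call a valued field $F$ {\it admissible} if it is an unramified algebraic extension of the henselization of some $\C(x_1,\dots,x_N)$ with the Gauss absolute value. Let $\OO$ be its valuation ring and $\kappa$ its residue field, and denote reduction by a bar. Every element of $F^\times$ is a constant times a unit. The ring $\OO$ is a filtered union of essentially \'etale $\OO_\C[x_1,\dots,x_N]$-algebras. Hence $\Omega^1_{\OO/\OO_\C}$ is free on the $dx_i$ and reduces to $\Omega^1_\kappa$. This lattice defines a norm $\|\cdot\|$ on forms and tensors over $F$, with $\|\dlog f\|\le1$ for all $f\in F^\times$.

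Let $h$ be an $H$-torsor over $F$. Represent the $y_i$ by units, and put $\theta_i=\dlog\bar y_i\in\Omega^1_\kappa$. Thus $\theta_3=\theta_1+\theta_2$ and $\theta_4=\theta_1-\theta_2$. We say that $h$ is {\it nondegenerate} if all four $\theta_i$ are nonzero, and we assume this for the rest of the section.

Each $L_i$ is then a field with valuation ring $\OO[y_i^{1/3}]$ and residue field $\kappa(\bar y_i^{1/3})$. Its Galois group acts trivially on the residue field, so norms of units reduce to cubes. Since $y_2$ is a norm from $L_1$, it follows that all $L_i$ have the same residue field $\kappa'$, with $\kappa'^{\,3}=\kappa^3(\bar y_1)$. In particular, the $\theta_i$ are proportional, and their ratios lie in $\kappa'^{\,3}$. For $i\in\{2,3\}$, let $\delta_i$ be the $\kappa$-derivation of $\kappa'$ with $\delta_i(\bar y_i^{1/3})=\bar y_i^{1/3}$, and put $\gamma_i=(\theta_1/\theta_i)^{1/3}\in\kappa'$. Nondegeneracy gives $\gamma_i\notin\F_3$.

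\begin{lemma}
\label{l:w}
Let $i\in\{2,3\}$. There is an integral element $w_i\in L_i$ such that $y_1$ is congruent to $1+\lambda^2w_i$ modulo $L_i^{\times3}$, and
\[
\bar w_i=\delta_i\gamma_i,\qquad\delta_i\bar w_i=\gamma_i-\gamma_i^3\ne0.
\]
\end{lemma}
\begin{proof}
Let $\sigma$ be the automorphism of $L_i$ that multiplies $y_i^{1/3}$ by $\zeta$. The operator $(\sigma-1)/\lambda$ preserves the valuation ring and reduces to $\delta_i$. Since $(y_i,y_1)=0$, there is a unit $z\in L_i$ with
\[
y_1=z^{1+\sigma+\sigma^2}=z^{(\sigma-1)^2}(z^\sigma)^3.
\]
Write $z^{\sigma-1}=1+\lambda\gamma$, so that $\bar\gamma=\delta_i\bar z/\bar z$. If $\bar z=\sum_jc_j\bar y_i^{j/3}$ with $c_j\in\kappa$, then $\bar y_1=\sum_jc_j^3\bar y_i^j$. This shows that $\bar\gamma^3=\theta_1/\theta_i$, that is, $\bar\gamma=\gamma_i$. Next,
\[
z^{(\sigma-1)^2}=\frac{1+\lambda\sigma(\gamma)}{1+\lambda\gamma}=1+\lambda^2w_i
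\quad\text{with}\quad\bar w_i=\delta_i\gamma_i.
\]
The operator $\delta_i+\gamma_i=\bar z^{-1}\circ\delta_i\circ\bar z$ equals its own cube, because $\delta_i$ does. Now \eqref{e:jacobson} gives $\delta_i^2\gamma_i=\gamma_i-\gamma_i^3$.
\end{proof}

\begin{lemma}
\label{l:normal}
Every $Q\in\Br(E/F)$ has the form $(y_1,1+\lambda u)$ with $u\in\OO$, and the algebras $\mathcal W(\bar w_2,\bar u)$ and $\mathcal W(\bar w_3,\bar u)$ over $\kappa'$ are then split. Conversely, if $\kappa$ is separably closed, then $(y_1,1+\lambda u)\in\Br(E/F)$ for every $u\in\OO$.
\end{lemma}
\begin{proof}
First consider a unit $1+\pi u$, where $u\in\OO$, $\pi\in\C$ and $|\lambda|\le|\pi|\le1$. Over $L_i$, with $i\in\{2,3\}$, the class $(y_1,1+\pi u)$ is represented by the algebra $\mathcal D$ with relations $\mathbf i^3=1+\lambda^2w_i$, $\mathbf j^3=1+\pi u$ and $\mathbf{ji}=\zeta\mathbf{ij}$. The elements $S=(\mathbf i-1)/\lambda^{2/3}$ and $T=(\mathbf j-1)/\pi^{1/3}$ satisfy
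\begin{gather*}
S^3+3\lambda^{-2/3}S^2+3\lambda^{-4/3}S=w_i,\qquad
T^3+3\pi^{-1/3}T^2+3\pi^{-2/3}T=u,\\
TS-ST=(\lambda/\pi)^{1/3}(1+\lambda^{2/3}S)(1+\pi^{1/3}T).
\end{gather*}
So the monomials $S^aT^b$ with $0\le a,b\le2$ span an order in $\mathcal D$. Its reduction is $\mathcal W(\bar w_i,\bar u)$ when $\pi=\lambda$, and it is $\kappa'[S,T]/(S^3-\bar w_i,T^3-\bar u)$ when $|\pi|>|\lambda|$. If the reduction has no zero divisors, then $\mathcal D$ is a division algebra. This proves that $\mathcal W(\bar w_i,\bar u)$ is split whenever $(y_1,1+\lambda u)$ is split by $L_i$. If $\kappa$ is separably closed and $\pi=\lambda$, the order is an Azumaya algebra over a strictly henselian ring, so $\mathcal D$ is split. This proves the converse assertion.

It remains to bring $Q=(y_1,c)$, with $c$ a unit, to the stated form. By \'etaleness, the monomials $x^I$ with $0\le I_i\le2$ generate $\OO/3$ as a module over its subring of cubes. The maximal ideal of that subring generates the maximal ideal of $\OO/3$. By Nakayama's lemma, the same generation statement therefore holds for any lift $v_1,\dots,v_N$ of a $3$-basis of $\kappa$. Take $v_1=y_1$ and write $c\equiv\sum c_I^3v^I\pmod3$. Let $c'$ be the sum of the terms involving only $v_1$, and let $r$ be the largest of the numbers $|c_I|^3$ over the remaining terms. The formula
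\begin{equation}
\label{e:norm}
N_{L_1/F}(a_0+a_1y_1^{1/3}+a_2y_1^{2/3})=a_0^3+a_1^3y_1+a_2^3y_1^2-3a_0a_1a_2y_1
\end{equation}
shows that $c'$ is congruent modulo $3$ to a norm $n$.

If $r\le|\lambda|$, then $c/n=1+\lambda u$, as required. If $|\lambda|<r<1$, then $c/n=1+\pi u$ with $|\pi|=r$ and $\bar u\notin\kappa^3(\bar y_1)=\kappa'^{\,3}$. If $r=1$, then $c$ itself has this form, with $\pi=1$. In the last two cases, $\delta_2\bar u=0\ne\delta_2\bar w_2$ implies that $\kappa'(\bar u^{1/3},\bar w_2^{1/3})$ has degree $9$ over $\kappa'$. So the reduction of the above order is a field, and $L_2$ does not split $Q$. This is a contradiction.
\end{proof}

For $Q=(y_1,1+\lambda u)$ and $Q_l=(y_1,1+\lambda u_l)$ in $\Br(E/F)$, define
\[
\omega(Q)=\theta_1\wedge d\bar u,\qquad
\Phi(Q_1,Q_2)=\frac{\theta_4}{\theta_2}\,\theta_1\wedge d\bar u_1\wedge d\bar u_2.
\]
By \eqref{e:norm}, the logarithmic differential of a norm from $L_1$ lies in $\OO\dlog y_1+3\Omega^1_{\OO/\OO_\C}$. It follows that for arbitrary presentations $Q=(y_1,c)$ and $Q_l=(y_1,c_l)$, and any representative $y_1$, the forms
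\begin{equation}
\label{e:raw}
\lambda^{-1}\dlog y_1\wedge\dlog c\qquad\text{and}\qquad
\lambda^{-2}\dlog y_1\wedge\dlog c_1\wedge\dlog c_2
\end{equation}
are integral and reduce to $\theta_1\wedge d\bar u$ and $\theta_1\wedge d\bar u_1\wedge d\bar u_2$. Hence $\omega$ is well defined and additive, and $\Phi$ is well defined, bilinear and alternating. The following bound is the main step in the proof of Theorem \ref{t:main}\,(ii).

\begin{proposition}
\label{p:poles}
Let $\nu$ be a divisorial valuation of $\kappa$, and put $m=\min_i\|\theta_i\|_\nu\le1$. Let $Q_1,Q_2\in\Br(E/F)$ and $\Phi=\Phi(Q_1,Q_2)$.
\begin{enumerate}
\item[(a)] We have $\|\Phi\|_\nu\le m^{1/3}$.
\item[(b)] If $m=1$, then $\|\omega(Q_l)\|_\nu\le1$ and $\|\Phi\|_\nu=\|\theta_1\wedge d\bar u_1\wedge d\bar u_2\|_\nu\le\|\omega(Q_1)\|_\nu\|\omega(Q_2)\|_\nu$.
\item[(c)] The form $\Phi$ is regular at $\nu$.
\end{enumerate}
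\end{proposition}
\begin{proof}
We drop the subscript $\nu$. By (N1), there is an adapted basis $z_1,\dots,z_N$ of $\kappa$ with $z_1-\bar y_1\in\kappa^3$. Then $z_1^{1/3},z_2,\dots,z_N$ is an adapted basis of $\kappa'$. Write $\theta_i=\ell_i\dlog z_1$. Any two of the $\ell_i$ span the others over $\F_3$, so at least three of the numbers $|\ell_i|$ are equal to their maximum $\mu$. Thus
\[
\Delta:=|\ell_1\ell_2\ell_3\ell_4|=\mu^3m.
\]
Let $\alpha_l$ be the differential of $\bar u_l$ in $\Omega^1_{\kappa'}$. It is obtained from the differential in $\Omega^1_\kappa$ by deleting the term in $\dlog z_1$. Hence
\begin{equation}
\label{e:norms}
\|\omega(Q_l)\|=|\ell_1|\,\|\alpha_l\|,\qquad
\|\Phi\|=|\ell_1\ell_4/\ell_2|\,\|\alpha_1\wedge\alpha_2\|.
\end{equation}

Fix $i\in\{2,3\}$ and put $w=\bar w_i$. The derivation of $\kappa'$ dual to $\dlog z_1^{1/3}$ is $\ell_i^{1/3}\delta_i$. Let $b$ be the absolute value of the coefficient of $\dlog z_1^{1/3}$ in $dw$, and let $B=\|dw\|\ge b$. Lemma \ref{l:w} gives
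\[
b^3=|\ell_i|\,\bigl|\ell_1/\ell_i-(\ell_1/\ell_i)^3\bigr|=\Delta/|\ell_i|^3.
\]
As $\alpha_l$ has no term in $\dlog z_1^{1/3}$, Lemmas \ref{l:weyl} and \ref{l:normal} yield
\[
b^3\|\alpha_l\|^3\le\|dw\wedge\alpha_l\|^3\le\max(1,B\|\alpha_l\|).
\]
Comparing the outer terms, and then substituting back, we obtain
\begin{equation}
\label{e:alpha}
\|\alpha_l\|\le B^{1/2}b^{-3/2},\qquad\|dw\wedge\alpha_l\|\le(B/b)^{1/2}.
\end{equation}
Choose a coordinate at which $dw$ attains its norm, and write $\alpha_l=e_l\,dw+\alpha_l'$, where $\alpha_l'$ vanishes in that coordinate. Then $\|e_l\,dw\|\le\|\alpha_l\|$ and $\|\alpha_l'\|=\|dw\wedge\alpha_l\|/B\le(Bb)^{-1/2}$. From $\alpha_1\wedge\alpha_2=e_1\,dw\wedge\alpha_2'+\alpha_1'\wedge\alpha_2$ we get
\[
\|\alpha_1\wedge\alpha_2\|\le b^{-2}=|\ell_i|^2\Delta^{-2/3}.
\]
By \eqref{e:norms}, the choices $i=2$ and $i=3$ give, respectively,
\[
\|\Phi\|\le m^{1/3}\mu/|\ell_3|\qquad\text{and}\qquad
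\|\Phi\|\le m^{1/3}\mu|\ell_3|/|\ell_2|^2.
\]
If $|\ell_3|=\mu$, the first bound proves (a). Otherwise $|\ell_2|=\mu$, and the second one does.

Suppose that $m=1$. Then all $|\ell_i|$ equal $1$, so $b=1$ and $|\gamma_i|=1$. We have $B\le|w|=|\delta_i\gamma_i|\le1$. Now \eqref{e:alpha} gives $\|\alpha_l\|\le1$, and (b) follows from \eqref{e:norms}.

If $m<1$, then (c) follows from (a) and (N2). Let $m=1$. Since $\|\alpha_l\|\le1$, the element $\bar u_l$ differs from an element of $\OO_\nu$ by an element of $\kappa'^{\,3}=\kappa^3(\bar y_1)$. Such a change does not affect $\Phi$, so we may assume that $\bar u_l\in\OO_\nu$. The ratio $\theta_4/\theta_2$ is a unit, and it remains to see that $\theta_1$ is regular. If not, then the order of $\bar y_1$ at $\nu$ is prime to $3$. The expansion $\bar y_2=\sum_{j=0}^2c_j^3\bar y_1^j$ then has a unique dominant term. For the corresponding $j$ we get $\|\theta_2-j\theta_1\|<1$, contrary to $m=1$.
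\end{proof}

\section{Retract rationality}
\label{s:retract}

\noindent
Let $\xi$ be a $G$-torsor over an admissible field $F$ with residue field $\kappa$. The quotient map $G\to H\times H$ gives two $H$-torsors, and so classes $y_i^{(j)}$ and forms $\theta_i^{(j)}$ for $1\le i\le4$ and $j=1,2$. Call $\xi$ {\it nondegenerate} if both $H$-torsors are.

Assume that this is the case. Let $F'$ be a field factor of the $C$-torsor $\xi/P$. It is a Galois extension of $F$ with group $C'\le C$. Its degree is prime to $3$ and the value group of $F$ is divisible, so $F'/F$ is unramified and $F'$ is admissible. Over $F'$ we have a $P$-torsor, hence two pairs of Brauer classes $(Q_1^{(j)},Q_2^{(j)})$. An element $g=(g_1,g_2)\in C'$ acts on the $j$-th pair through the matrix $g_j$. The forms $\Phi_j=\Phi(Q_1^{(j)},Q_2^{(j)})$ over the residue field of $F'$ therefore satisfy
\[
g^*\Phi_j=\det(g_j)\Phi_j=\pm\Phi_j.
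\]
Consequently
\[
I(\xi)=(\Phi_1\wedge\Phi_2)^{\otimes2}
\]
descends to an element of $(\Omega^6_\kappa)^{\otimes2}$. It does not depend on $F'$, because $C$ permutes the factors of $\xi/P$ transitively. By construction, nondegeneracy and $I$ are preserved by extensions of admissible fields with separable residue field extension.

\begin{lemma}
\label{l:regular}
The tensor $I(\xi)$ is regular at every divisorial valuation $\nu$ of $\kappa$. If $\|I(\xi)\|_\nu=1$, then $\|\theta_i^{(j)}\|_\nu=1$ for all $i$ and $j$.
\end{lemma}
\begin{proof}
Extend $\nu$ to the residue field of $F'$. The second assertion follows from Proposition \ref{p:poles}\,(a) and (N3). If the inertia group is trivial, the first assertion follows from Proposition \ref{p:poles}\,(c).

Otherwise the inertia group is cyclic, generated by some $g=(g_1,g_2)\ne1$. We claim that $\|\Phi_j\|_\nu<1$ whenever $g_j\ne1$. By Proposition \ref{p:poles}\,(a), we may assume that all $\theta_i^{(j)}$ have norm $1$. For a suitable $Q\in\{Q_1^{(j)},Q_2^{(j)}\}$, the class $Q'=g^*Q-Q$ is a linear combination of $Q_1^{(j)}$ and $Q_2^{(j)}$ with coefficients not both zero. Hence $\Phi_j=\pm\Phi(Q',Q'')$ for another such combination $Q''$. By (N3), the form $\omega(Q')=g^*\omega(Q)-\omega(Q)$ has norm less than $1$. The claim now follows from Proposition \ref{p:poles}\,(b).

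Let $\varpi$ be a uniformizer of $\kappa$. The tensor $\Phi_j^{\otimes2}$ is defined over $\kappa$, so $\|\Phi_j\|_\nu^2$ is an integral power of $|\varpi|_\nu$. If both $g_1$ and $g_2$ are nontrivial, the claim thus gives $\|\Phi_1\wedge\Phi_2\|_\nu\le|\varpi|_\nu$. If only $g_j$ is nontrivial, then $\det g_j=1$ by \eqref{e:C}. In this case $\Phi_j$ is defined over the inertia field, so its norm is itself an integral power of $|\varpi|_\nu$, and we get the same bound. Therefore $\|I(\xi)\|_\nu\le|\varpi|_\nu^2$, and (N2) applies.
\end{proof}

\begin{proposition}
\label{p:obstruction}
Let $\xi$ be a nondegenerate $G$-torsor over an admissible field $K$. If $I(\xi)\ne0$, then $\xi$ is not linked to the trivial torsor.
\end{proposition}
\begin{proof}
Suppose that $\Xi$ is a $G$-torsor over an open subset of $\PP^1_K$, with fibre $\xi$ at $t=0$ and trivial fibre at $t=\infty$. Let $\kappa$ be the residue field of $K$, and let $x_1,\dots,x_N$ be as in the definition of admissibility. For $\rho>0$, let $F_\rho$ be the henselization of $K(t)$ for the absolute value $|\sum a_jt^j|_\rho=\max|a_j|\rho^j$. It is admissible. Its residue field is $\kappa(\tau)$, where $\tau$ is the reduction of $t/a$ for some $a\in\C$ with $|a|=\rho$. The forms $dx_1,\dots,dx_N,\dlog t$ are orthonormal for every $\rho$. So the norm $\|\cdot\|_\rho$ of a fixed tensor over $K(t)$ is a continuous function of $\rho$.

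Let $\mathcal R\subseteq(0,\infty)$ be the set of $\rho$ for which $\Xi$ is nondegenerate over $F_\rho$. Choose representatives $y_i^{(j)}\in K(t)^\times$. Then $\mathcal R$ is defined by the eight equations $\|\dlog y_i^{(j)}\|_\rho=1$, and is closed. For $\rho\in\mathcal R$, put $I(\rho)=I(\Xi_{F_\rho})$. Closed points of $\PP^1_\kappa$ give divisorial valuations, so Lemma \ref{l:regular} shows that $I(\rho)$ is regular on $\PP^1_\kappa$. The sheaf of absolute differentials of $\PP^1_\kappa$ is $(\Omega^1_\kappa\otimes\OO_{\PP^1})\oplus\OO_{\PP^1}(-2)$. It follows that
\[
I(\rho)\in(\Omega^6_\kappa)^{\otimes2}.
\]

We show that $I(\rho)$ is locally constant on $\mathcal R$. Let $F'$ be a field factor of $\Xi/P$ over $K(t)$. Write the Brauer classes over $F'$ as $Q_l^{(j)}=(y_1^{(j)},c_l^{(j)})$, and put
\[
\Psi=\bigwedge_{j=1,2}\lambda^{-2}\dlog y_1^{(j)}\wedge\dlog c_1^{(j)}\wedge\dlog c_2^{(j)}.
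\]
Let $\Theta$ be the average of the Galois conjugates of $\Psi^{\otimes2}$. It is a tensor over $K(t)$. For $\rho\in\mathcal R$, the description \eqref{e:raw} shows that all these conjugates are integral and have the same reduction. As $[F':K(t)]$ is prime to $3$, this is also the reduction of $\Theta$. Put $\Lambda_i=(\dlog y_i^{(1)}\otimes\dlog y_i^{(2)})^{\otimes2}$. The definition of $\Phi$ gives
\[
\bar\Lambda_4\otimes\bar\Theta=\bar\Lambda_2\otimes I(\rho),\qquad\bar\Lambda_2\ne0.
\]
Thus, for an integral tensor $\Upsilon$ over $K$ and $\rho\in\mathcal R$, the equality $I(\rho)=\bar\Upsilon$ is equivalent to $\|\Lambda_4\otimes\Theta-\Lambda_2\otimes\Upsilon\|_\rho<1$. This is an open condition on $\rho$.

Hence $\mathcal S=\{\rho\in\mathcal R\mid I(\rho)=I(\xi)\}$ is open and closed in $\mathcal R$, and in particular closed in $(0,\infty)$. Let $\rho\in\mathcal S$. The nonzero constant tensor $I(\rho)$ has norm $1$ for the valuations $\tau=0$ and $\tau=\infty$. By Lemma \ref{l:regular}, so do all the $\theta_i^{(j)}$. For $\tau=0$, this means that each $\dlog y_i^{(j)}$ has a coefficient $f\in K(t)$ with $|f|_\rho=1$ whose reduction has neither a zero nor a pole at $\tau=0$. Then $|f|_{\rho'}=1$ for all $\rho'$ slightly smaller than $\rho$. Since $\|\dlog y_i^{(j)}\|_{\rho'}\le1$ always holds, these $\rho'$ lie in $\mathcal R$. The valuation $\tau=\infty$ gives the same for $\rho'$ slightly larger than $\rho$. So $\mathcal S$ is open in $(0,\infty)$.

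Finally, the scheme of isomorphisms between $\Xi$ and the constant torsor $\xi$ is finite \'etale near $t=0$, and it has a $K$-point over $0$. Near that point it is given by an equation $f(t,v)=0$, with $f\in K[t,v]$, $f(0,0)=0$ and $(\partial f/\partial v)(0,0)\ne0$. For small $\rho$, Hensel's lemma provides a solution $v\in F_\rho$ close to $0$. Hence $\Xi\cong\xi$ over $F_\rho$, and $\rho\in\mathcal S$. By connectedness, $\mathcal S=(0,\infty)$. The same argument at $t=\infty$ shows that $\Xi$ is trivial over $F_\rho$ for large $\rho$, and then $\rho\notin\mathcal R$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}\,{\rm(ii)} and {\rm(iii)}]
Let $K$ be the strict henselization of the rational function field over $\C$ in six variables $v^{(j)},u_1^{(j)},u_2^{(j)}$, $j=1,2$, for the Gauss absolute value. For each $j$, put $y_1^{(j)}=v^{(j)}$ and $y_2^{(j)}=1-v^{(j)}$. By the Steinberg relation, this pair comes from an $H$-torsor. That torsor is nondegenerate, since $\theta_1^{(j)}\neq0$ and $\theta_2^{(j)}/\theta_1^{(j)}=\bar v^{(j)}/(\bar v^{(j)}-1)\notin\F_3$.

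By Lemma \ref{l:normal} and \eqref{e:exact}, there is a $P$-torsor above these two $H$-torsors whose Brauer classes are $Q_l^{(j)}=(y_1^{(j)},1+\lambda u_l^{(j)})$. Let $\xi$ be the induced $G$-torsor. The form $\Phi_1\wedge\Phi_2$ is a nonzero multiple of the exterior product of the differentials of the six variables. So $I(\xi)\ne0$, and by Proposition \ref{p:obstruction} the torsor $\xi$ is not linked to the trivial one. Lemma \ref{l:linked}\,(a) now gives (ii).

The field $K$ is henselian, with divisible value group and separably closed residue field of characteristic $3$. Its absolute Galois group is therefore a pro-$3$ group, and Lemma \ref{l:linked}\,(b) gives (iii).
\end{proof}

\section{Applications}
\label{s:app}

\noindent
We first deduce the vanishing of the cohomological obstructions.

\begin{proof}[Proof of Corollary \ref{c:main}]
By \cite[Theorem 2.11]{Mer08}, a smooth proper variety over a field is universally $\CH_0$-trivial if and only if, for every cycle module, its unramified elements are exactly the constant ones. Apply this to $X_K$ and to Galois cohomology with coefficients in $\QZ$. For $K=\C$ and $n=2$ we get $\B_0(G)=0$ by \cite{Bog88}. The negative answer to Noether's problem is contained in Theorem \ref{t:main}\,(ii).
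\end{proof}

The unramified cohomology of any finite group is also that of a counterexample.

\begin{corollary}
\label{c:product}
Let $\Gamma$ be a finite group with a faithful complex representation $V'$. Then $\C(V\oplus V')^{G\times\Gamma}$ is not retract rational, and its unramified cohomology is that of $\C(V')^\Gamma$.
\end{corollary}
\begin{proof}
The torsor $\xi$ constructed above induces a $G\times\Gamma$-torsor. This is not linked to the trivial one, as we see by projecting to $G$. The first assertion follows from Lemma \ref{l:linked}. Let $X'$ be a smooth projective model of $V'/\Gamma$. By Corollary \ref{c:main}, an unramified class on $X\times X'$ comes from a unique class over $\C(X')$. Restriction to $\{x\}\times X'$ shows that the latter class is unramified.
\end{proof}

\begin{corollary}
\label{c:generic}
The group $G$ has no generic Galois extension over any field of characteristic zero.
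\end{corollary}
\begin{proof}
By Saltman \cite{Sal84b}, a generic $G$-extension over an infinite field exists if and only if the field of invariants of the regular representation is retract rational over that field. In characteristic zero, this property would descend to a finitely generated subfield, and hence would hold over $\C$.
\end{proof}

Two questions remain. The proof of Theorem \ref{t:main}\,(i) depends on averaging over a group of order prime to $3$, and we do not know whether a $p$-group can have the properties in Corollary \ref{c:main}. Also, the commuting probability of $G$ is at most that of $H\times H$, namely $(11/27)^2$. The example therefore does not decide whether the bound $1/4$ of \cite{JM13} forces retract rationality.

\end{document}
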